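# Zero-Energy Localization Transition and Its Critical Exponents on Random Graphs with Bogoliubov-de Gennes Symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Bogoliubov-de Gennes (BdG) Hamiltonian of class C on a random regular graph (RRG) with Gaussian on-site energy and Gaussian complex pairing. The cavity approach gives closed equations for the disorder-averaged density of states. For every degree $d\ge3$ we prove that there is a localization transition at zero energy, and we find the scaling function of the density of states near it. The density of states is the order parameter and behaves as $|E|^{1/2}$ at criticality. In contrast to the usual RRG, the regularized inverse participation ratio vanishes continuously. For $d\ge9$ we prove that the order parameter, the inverse localization length and the inverse participation ratio vanish with exponents $1$, $1$ and $2$.

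## 1 Introduction

Seven of the ten symmetry classes of disordered Hamiltonians have a distinguished energy $E=0$ [1,2]. The density of states (DOS) may be critical there, whereas in the Wigner-Dyson classes it does not serve as an order parameter [3]. Class C describes singlet superconductors without time-reversal symmetry. Its DOS is expected to be positive in the metal and to vanish as $E^2$ in the insulator [4].

Exact results for class C come from network models with Haar-distributed SU(2) matrices on the links, which map to classical random walks [5,6]. The closest earlier work is that of Beamond, Cardy and Chalker [6], who solved such a network on a Cayley tree and found percolation-type exponents. Their mapping relies on the Haar average and does not cover tight-binding Hamiltonians with Gaussian disorder. Tight-binding models were simulated in four dimensions in [7], where the infinite-dimensional exponent of the orthogonal class was assumed to carry over to the BdG classes. In dense random matrices, a Gaussian perturbation of critical strength turns a quadratic zero of the DOS into a square-root zero [8].

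Localization on the RRG is a standard caricature of localization in Fock space [9]. In the orthogonal class, the cavity approach [10] predicts an essential singularity of the order parameter and a jump of the inverse participation ratio (IPR) [11,2]. Extended states and mobility edges are known rigorously in that class [12–14], and a chiral Cayley tree was considered in [15]. Kochergin [16] studied chiral and BdG ensembles on random graphs. He calculated the DOS without disorder, treated the disordered case numerically, and left open how the critical exponents depend on the symmetry class. Here we calculate the critical DOS with disorder and answer this question for class C.

Let $H$ have $2\times2$ Nambu blocks on a graph with $N$ nodes, let $\mu$ be its normalized DOS, and put $g=(\eta+iH)^{-1}$. We take $N\to\infty$ first and then $\eta\downarrow0$. Angle brackets denote the disorder average. The local DOS at zero energy is $Y_x/\pi$, where $Y_x=\frac12\operatorname{tr}g_{xx}$, and
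$$
M(\eta)=\langle Y_0\rangle=\int\frac{d\mu(E)}{\eta+iE}.
$$
Spatial decay is measured by
$$
C_n=\lim_{\eta\downarrow0}\sum_{\operatorname{dist}(0,y)=n}\langle|g_{0y}|^2\rangle,\qquad
\chi=\lim_{\eta\downarrow0}\sum_y\langle|g_{0y}|^2\rangle=\lim_{\eta\downarrow0}\frac M\eta ,
$$
where $|\cdot|$ is the operator norm and the last equality is the Ward identity. For the eigenvectors we use the resolvent regularization of the IPR,
$$
I=\lim_{\eta\downarrow0}\frac{\langle Y_0^2\rangle}{\int w_\eta^2\,d\mu}
=\lim_{\eta\downarrow0}\frac{2\eta\langle Y_0^2\rangle}{M-\eta\,\partial_\eta M},
\qquad w_\eta(E)=\frac{\eta}{E^2+\eta^2}. \tag{1}
$$
On a finite graph, the diagonal terms of the eigenvector expansion of this ratio give the average of $\sum_x|\psi(x)|^4$ with weight $w_\eta^2$.

## 2 Superconducting ensemble

On an RRG of degree $d=K+1$, consider
$$
H=\begin{pmatrix}H_0&\Delta\\ \bar\Delta&-H_0\end{pmatrix},\qquad
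H_0=\mathrm{Adj}+\operatorname{diag}(\varepsilon_x),\qquad \Delta=\operatorname{diag}(\Delta_x),
$$
where $\mathrm{Adj}$ is the adjacency matrix. For the constant real gap used in [16], the eigenvectors are those of $H_0$ multiplied by a spinor, so the transition is the orthogonal one.

We instead take $\varepsilon_x$, $\operatorname{Re}\Delta_x$ and $\operatorname{Im}\Delta_x$ to be independent centered Gaussians of variance $W^2$. The on-site block is then $b_x\cdot\tau$, where $\tau$ are the Pauli matrices and $b_x\in\mathbb R^3$ is isotropic. The relation $\tau_yH^T\tau_y=-H$ holds, and the class is C.

For $\operatorname{Re}\eta>K+1$ the expansion of $g$ in the hopping converges uniformly in the disorder. Since the RRG has few short cycles, its DOS converges in probability to that of the $(K+1)$-regular tree. We work on this tree from now on.

**Theorem.** *Let $K\ge2$ and $W_c=\sup\{W:\limsup_{\eta\downarrow0}M>0\}$. Then*
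$$
(K-K^{1/K})/3\le W_c^2\le K .
$$
*There is a real-analytic function $\delta(W)$ near $W_c$, positive for $W<W_c$ and negative for $W>W_c$, such that the following hold with the positive constants $c_1,\dots,c_4$ of Eq. (10).*

*(a) Near $(W,E)=(W_c,0)$ the DOS has a continuous density $\rho$. As $(W,E)\to(W_c,0)$,*
$$
\rho(E)=(1+o(1))\,\frac{c_3}{2\pi c_2}\operatorname{Re}\Big(\delta+\sqrt{\delta^2+4ic_1c_2E}\Big). \tag{2}
$$
*Thus $\rho(0)\propto\delta$ in the metal, $\rho(E)\propto|E|^{1/2}$ at $W_c$, and $\rho(E)\propto E^2/|\delta|^3$ for $|E|\ll\delta^2$ in the insulator.*

*(b) For $W$ slightly above $W_c$, $C_n/(1+\delta)^n$ has a finite positive limit as $n\to\infty$. As $W\downarrow W_c$,*
$$
\chi\sim\frac{c_1c_3}{|\delta|},\qquad I\sim\frac{2c_4}{c_1c_2c_3}\,\delta^2 .
$$
*At $W_c$ and slightly below it, $\chi=\infty$ and $I=0$.*

*(c) If $K\ge8$, then $\delta'(W_c)<0$, $W_c^2\ge K-2.52$, and $C_n$ decays exponentially for every $W>W_c$. If $K\ge18$, then also $\liminf_{\eta\downarrow0}M>0$ for every $W<W_c$.*

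We derive the cavity equations in this section and analyze them in the next.

### Cavity equations

Conjugation by $\tau_z$ on the odd generations of the tree turns the hopping into the identity and preserves the law of the $b_x$. For $\eta>0$, the cavity Green function then satisfies
$$
\Gamma=S^{-1},\qquad S=\eta+ib\cdot\tau+\sum_{j=1}^K\Gamma_j, \tag{3}
$$
with independent copies $\Gamma_j$. The block $g_{00}=S_0^{-1}$ is given by the same formula with $K+1$ terms.

These matrices are quaternions $q=Y+iX\cdot\tau$ with $Y>0$ and $|q|^2=Y^2+|X|^2$. Their laws are invariant under rotations of $X$. The rotation average of $e^{-tq_{11}}$ is
$$
f_q(t)=e^{-tY}\,\frac{\sin t|X|}{t|X|}.
$$

In the orthogonal class, matrix inversion acts on such transforms through a Bessel kernel [11,12]. Here two kernels are needed. Put
$$
j_\nu(v)=v^{-\nu/2}J_\nu(2\sqrt v)=\sum_{n\ge0}\frac{(-v)^n}{n!\,(n+\nu)!},
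$$
$$
\mathcal J_1f(t)=\int_0^\infty j_1(tt')f(t')\,t'dt',\qquad
\mathcal J_3f(t)=t^2\int_0^\infty j_3(tt')f(t')\,t'dt'.
$$
For $v\ge0$ we have $|j_\nu|\le1/\nu!$ and $j_\nu'=-j_{\nu+1}$. In particular $0\le1-j_1(v)\le v/2$.

**Lemma 1.** *For $Y>0$,*
$$
|q|^{-2}f_{1/q}=\mathcal J_1f_q,\qquad (1+tY|q|^{-2})f_{1/q}=1-\mathcal J_3[(1+tY)f_q].
$$

*Proof.* Let $z_\pm=(Y\pm i|X|)^{-1}$, so that $z_+z_-=|q|^{-2}$ and $y:=(z_++z_-)/2=Y|q|^{-2}$. With $\sigma_n=(z_-^{n+1}-z_+^{n+1})/(z_--z_+)$,
$$
\int_0^\infty t^{n+1}f_q\,dt=n!\,z_+z_-\sigma_n,\qquad f_{1/q}(t)=\sum_{n\ge0}\frac{(-t)^n\sigma_n}{(n+1)!}.
$$
Termwise integration, which converges absolutely, gives the first identity.

The coefficient of $(-t)^{n+2}/(n+3)!$ in $\mathcal J_3[(1+tY)f_q]$ is
$$
z_+z_-\sigma_n+(n+1)y\sigma_{n+1}=(n+3)y\sigma_{n+1}-\sigma_{n+2}.
$$
This is minus the corresponding coefficient of $(1+ty)f_{1/q}$. The latter series has constant term $1$ and no linear term. ∎

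Define
$$
F=\langle f_\Gamma\rangle,\qquad B=\langle Yf_\Gamma\rangle,\qquad A=F+tB,\qquad
\phi=e^{-W^2t^2/2},\qquad \phi_\eta=\phi\,e^{-\eta t}.
$$
By independence, $\langle f_S\rangle=\phi_\eta F^K$ and $\langle Y_Sf_S\rangle=\phi_\eta F^{K-1}(\eta F+KB)$. Lemma 1 then gives the closed system
$$
\begin{cases}
A=1-\mathcal J_3\big[\phi_\eta F^{K-1}\big((1+\eta t)F+KtB\big)\big],\\[2pt]
B=\mathcal J_1\big[\phi_\eta F^{K-1}(\eta F+KB)\big],
\end{cases}
\qquad F=A-tB. \tag{4}
$$
Since $\int f_q\,t\,dt=|q|^{-2}$ and $\int f_q\,t^2dt=2Y|q|^{-4}$, the observables are
$$
M=\int_0^\infty R\,t\,dt,\qquad \langle Y_0^2\rangle=\frac12\int_0^\infty R\,t^2dt,\qquad
R=\phi_\eta F^K\big(\eta F+(K+1)B\big). \tag{5}
$$

We consider (4) in $\mathcal B^2$, where $\mathcal B$ is the space of continuous functions on $[0,\infty)$ that are $o(t^3)$ at infinity, with norm $\sup|f|/(1+t)^3$. The Gaussian factor makes the right-hand sides analytic in $(A,B,W,\eta)$, including complex $\eta$. By the kernel bounds and the Arzelà-Ascoli theorem, these maps and their derivatives in $(A,B)$ are compact.

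We call the solution that comes from (3) *physical*. It satisfies $|F|\le1$ and
$$
|B|\le B(0),\qquad B(0)^2\le\langle|\Gamma|^2\rangle=\int\phi_\eta F^K\,t\,dt\le W^{-2}. \tag{6}
$$
It therefore stays in a compact set when $0<\eta\le1$ and $W$ ranges over a compact subset of $(0,\infty)$. By strong resolvent convergence it is continuous in $(W,\eta)$ for $\eta>0$.

As $\eta\downarrow0$, the conditions $M\to0$ and $B(0)\to0$ are equivalent. Indeed,
$$
\langle Y_1/|S_0|^2\rangle\le M\le\big(\eta+(K+1)B(0)\big)/W^2,
$$
where $Y_1$ belongs to a neighbor of the root. By (6), $|S_0|$ is tight and $Y_1$ is bounded in $L^2$.

## 3 Localization transition

### Strong and weak disorder

**Lemma 2.** *If $W^2>K$, then $B(0)\to0$ as $\eta\downarrow0$. If $3W^2<K-K^{1/K}$, then $\liminf_{\eta\downarrow0}B(0)>0$.*

*Proof.* Equation (4) at $t=0$ gives $B(0)\le(\eta+KB(0))/W^2$, which proves the first claim.

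For the second we use a convexity estimate in the spirit of [17]. Let $D=\langle1/Y\rangle$, which is finite for $\eta>0$. We have $1/Y=Y_S+|X_S|^2/Y_S$. The cross terms in $|X_S|^2$ vanish on averaging over directions, so
$$
D=\eta+KB(0)+\Big\langle\frac{3W^2+\sum_j|X_j|^2}{Y_S}\Big\rangle .
$$
The inequality of arithmetic and geometric means gives $\langle Y_S^{-K}\rangle\le(D/K)^K$. Writing $\Gamma_j=S_j^{-1}$, we also have
$$
\frac{\sum_j|X_j|^2}{Y_S}\le\max_j\frac{|\Gamma_j|^2}{Y_j}=\max_j\frac1{Y_{S_j}},
$$
and the mean of this maximum is at most $K^{1/K}D/K$. Together with $D\ge1/B(0)$, this yields
$$
B(0)\big(\eta+KB(0)\big)\ge1-\frac{3W^2+K^{1/K}}K .\qquad∎
$$

Lemma 2 gives the bounds on $W_c$ in the theorem.

### Stability of the insulator

We regard functions of $t$ as radial Fourier transforms on $\mathbb R^3$. For a radial density $h$, let $h^*(x)=|x|^{-6}h(x/|x|^2)$ be its image under inversion. Suppose that $h\in L^1$ and that $\hat h$ has Gaussian decay. Integrating Lemma 1 against $h(X)$ and letting $Y\downarrow0$ gives
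$$
\mathcal J_1\hat h=\widehat{|x|^2h^*},\qquad \mathcal J_3\hat h=\hat h(0)-\widehat{h^*}. \tag{7}
$$
Moreover, $\int\hat h\,t\,dt=\int h\,|x|^{-2}dx$ and $\int\hat h\,t^2dt=2\pi^2h(0)$. This implies the following positivity rule.

**(P)** The integral of $\phi$ times a product of transforms of nonzero finite positive isotropic measures, against $t\,dt$ or $t^2dt$, is strictly positive.

An *insulating solution* is the characteristic function $A$ of an isotropic law such that $A=1-\mathcal J_3[\phi A^K]$. Then $(A,0)$ solves (4) at $\eta=0$. Put $m=\phi A^{K-1}=\hat p$, where $p$ is a strictly positive probability density.

The first equation in (4) has no term linear in $B$ at $\eta=0$. The linearization at $(A,0)$ is therefore block diagonal, with blocks $L$ and $KT$, where
$$
Lf=-K\mathcal J_3[mf],\qquad Tf=\mathcal J_1[mf].
$$

**Lemma 3.** *For an insulating solution, statements (i) and (ii) hold.*

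*(i) The operator $T$ has an algebraically simple eigenvalue $\lambda>0$, and the rest of its spectrum has smaller modulus. The eigenfunction $e$ is the transform of a positive density.*

*(ii) If $K\lambda\le1$, then $1-L$ is invertible.*

*(iii) Suppose that $(W_n,\eta_n)\to(W,0)$ and that $B(0)\to0$ along the physical solutions. Then a subsequence converges to $(A,0)$, where $A$ is an insulating solution with $K\lambda\le1$.*

*Proof.* (i) On radial $L^1(\mathbb R^3)$ define
$$
(\mathcal T\beta)(x)=|x|^{-4}(p*\beta)(x/|x|^2).
$$
By (7), $\widehat{\mathcal T\beta}=T\hat\beta$.

For $f\in\mathcal B$ we have $mf=\hat h$ with $h\in L^2\cap L^\infty$. Hence $\mathcal Rf=|x|^2h^*$ defines a bounded map $\mathcal B\to L^1$. If $\mathcal F$ is the Fourier transform, then $\mathcal T=\mathcal R\mathcal F$, and $T=\mathcal F\mathcal R$ by density. So $T$ and $\mathcal T$ have the same nonzero eigenvalues, with multiplicities, and $\mathcal T^2=\mathcal RT\mathcal F$ is compact.

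Jentzsch's theorem [18, Theorem V.6.6] applies to an integral operator on $L^1$ with a strictly positive kernel and a compact power. It states that the spectral radius is a positive eigenvalue, that its eigenfunction is positive and unique up to scale, and that all other eigenvalues have smaller modulus. This applies to $\mathcal T$.

By (P) we may normalize $\int me^2\,t\,dt=1$. The kernel of $\mathcal J_1$ is symmetric, so the functional $\ell(f)=\int mef\,t\,dt$ satisfies
$$
\ell(Tf)=\lambda\ell(f),\qquad \ell(\mathcal J_1f)=\lambda\int ef\,t\,dt. \tag{8}
$$
Since $\ell(e)=1$, the eigenvalue is algebraically simple.

(ii) As $L$ is compact, it suffices to exclude a real $f=Lf\ne0$. Such an $f$ vanishes at $0$. Both $f$ and $A$ have two polynomially bounded derivatives, so $mf\in H^2(\mathbb R^3)$. Consequently $mf=\hat h_1$ with $h_1\in L^1\cap L^\infty$ and $\int h_1=0$. By (7), $f=\hat h$ with $h=Kh_1^*$, and $h_1=p*h$.

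Consider the Coulomb field $V_h=(x/|x|^3)*h$. Gauss's law gives $|V_h(x)|=|x|^{-2}\big|\int_{|y|<|x|}h\big|$. Using $\int h_1=0$, we obtain
$$
|V_h(x)|=K|x|^{-4}\,|V_{h_1}(x/|x|^2)| .
$$
The function $|V_h|$ is $O(|x|^{-2})$ at the origin and $O(|x|^{-5})$ at infinity, so it is integrable.

Now $V_{h_1}=p*V_h$. A nonzero radial field does not have constant direction, so $|p*V_h|<p*|V_h|$ everywhere. Therefore $|V_h|<K\mathcal T|V_h|$. Applying $\ell\circ\mathcal F$ and (P) gives $K\lambda>1$, a contradiction.

(iii) Compactness gives a limit $(A,0)$. The functions $F$ and $B/B(0)$ are positive definite on $\mathbb R^3$, and so are their limits. Hence $A$ is an insulating solution.

The ratio $\eta/B(0)$ is bounded, because $B(0)\ge\eta\langle|\Gamma|^2\rangle$ and $\langle|\Gamma|^2\rangle\to\int\phi A^Kt\,dt>0$. Divide the second equation in (4) by $B(0)$ and pass to a further subsequence. The limit satisfies
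$$
\tilde B=KT\tilde B+r\,\mathcal J_1[\phi A^K],\qquad r\ge0,\quad \tilde B(0)=1 .
$$
Applying $\ell$ gives $(1-K\lambda)\ell(\tilde B)\ge0$, and $\ell(\tilde B)>0$ by (P). ∎

### The critical point

Choose $W_n\downarrow W_c$ and $\eta_n\downarrow0$ with $B(0)\to0$. Lemma 3 gives a limit $(A_c,0)$ with $K\lambda\le1$ and $1-L$ invertible.

By the implicit function theorem, $A_c$ continues to an analytic family $A_W$ solving $A=1-\mathcal J_3[\phi A^K]$. The simple eigenvalue and its eigenvectors continue to analytic families $\lambda(W)$, $e_W$, $\ell_W$, with $\ell_W(e_W)=1$. Set
$$
\delta(W)=K\lambda(W)-1 .
$$

We will use the following trapping argument. Suppose that all solutions of (4) in a fixed closed ball around $(A_c,0)$ tend to its center as $(W,\eta)\to(W_c,0)$. Then no solution lies on the boundary of the ball when $|W-W_c|$ and $\eta>0$ are small. The physical solution is continuous and lies in the ball at $(W_n,\eta_n)$. It therefore lies in the ball for all such $(W,\eta)$.

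If $\delta(W_c)<0$, the linearization of (4) is invertible, and the unique nearby solution has $B=O(\eta)$. By trapping, $M\to0$ on both sides of $W_c$. This contradicts the definition of $W_c$, so $\delta(W_c)=0$.

We now make the usual reduction at a simple eigenvalue [19]. Replace the left-hand side $B$ of the second equation in (4) by $B+\vartheta e_W$, and add the condition $\ell_W(B)=a$. This system has an invertible linearization in $(A,B,\vartheta)$. It determines them as analytic functions of $(a,W,\eta)$. The solutions of (4) near $(A_c,0)$ correspond exactly to the small zeros $a$ of $\vartheta$.

At $W=W_c$ and $\eta=0$ we have $A=A_c+O(a^2)$ and $B=ae+O(a^2)$. The quadratic term of the second equation is $-K(K-1)\mathcal J_1[\phi A^{K-2}tB^2]$. Applying $\ell_W$ and using (8), we find
$$
\vartheta(0,W,0)=0,\quad \partial_a\vartheta(0,W,0)=\delta(W),\quad
\partial_\eta\vartheta(0,W_c,0)=c_1,\quad \partial_a^2\vartheta(0,W_c,0)=-2c_2 . \tag{9}
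$$
With all functions taken at the critical point, the constants are
$$
\begin{aligned}
c_1&=\frac1K\int\phi A^Ke\,t\,dt, & c_2&=(K-1)\int\phi A^{K-2}e^3\,t^2dt,\\
c_3&=K(K+1)\,c_1, & c_4&=\frac{K+1}2\int\phi A^Ke\,t^2dt .
\end{aligned} \tag{10}
$$
They are positive by (P).

By the Weierstrass preparation theorem, $\vartheta=0$ is equivalent to $a^2-Pa-Q=0$, with $P$ and $Q$ analytic in $(W,\eta)$. Equation (9) gives
$$
P=(1+o(1))\frac{\delta}{c_2}+O(\eta),\qquad Q=(1+o(1))\frac{c_1}{c_2}\eta .
$$
Both roots tend to zero as $(W,\eta)\to(W_c,0)$, so trapping applies. By (5), $M$ and $\langle Y_0^2\rangle$ are analytic functions of $(a,W,\eta)$, with
$$
M=(c_3+o(1))\,a+O(\eta),\qquad \langle Y_0^2\rangle=(c_4+o(1))\,a+O(\eta). \tag{11}
$$

For $\eta>0$ the product of the roots is $-Q$. Hence they have opposite signs, and $\eta=o(|a|)$ for each. Since $M>0$, the physical root is
$$
a=\tfrac12\big(P+\sqrt{P^2+4Q}\,\big). \tag{12}
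$$

It follows that $\lim_{\eta\downarrow0}M>0$ exactly when $\delta(W)>0$. By the definition of $W_c$, we have $\delta\le0$ to its right and $\delta>0$ at points arbitrarily close on its left. Being analytic, $\delta$ has an isolated zero at $W_c$ and changes sign there.

### Density of states

For real $W$ near $W_c$, the discriminant $P^2+4Q$ has exactly one zero in a fixed small disc of complex $\eta$, because its $\eta$-derivative is close to $4c_1/c_2$. This zero is real by conjugation symmetry. It is nonpositive because the discriminant is positive for $\eta>0$.

Thus (12) defines an expression for $M$ that is analytic in the right half-disc and continuous up to the imaginary axis. By the identity theorem it equals $\int d\mu/(\eta+iE)$ there. Hence $\mu$ has the continuous density $\rho(E)=\pi^{-1}\operatorname{Re}M(-iE)$ near zero, and
$$
M=\frac{c_3}{2c_2}\Big(\delta+\sqrt{\delta^2+4c_1c_2\eta}\Big)+o\big(|\delta|+|\eta|^{1/2}\big).
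$$

Fix a small $\epsilon>0$. Outside the region $\{\delta<0,\ |E|\le\epsilon\delta^2\}$, the real part of the main term at $\eta=-iE$ is comparable to $|\delta|+|E|^{1/2}$. This proves (2) there.

Inside that region, put $\eta=\delta^2\zeta$. As $W\downarrow W_c$, the analytic functions $M/|\delta|$ converge uniformly on a fixed disc of $\zeta$ to
$$
\frac{c_3}{2c_2}\big(\sqrt{1+4c_1c_2\zeta}-1\big).
$$
They have real Taylor coefficients and vanish at $\zeta=0$. Their real parts at $\zeta=iy$ are therefore power series in $y^2$ without a constant term. By Cauchy's estimates, these real parts still converge uniformly after division by $y^2$. This completes the proof of (a).

### Localization length and IPR

The same estimates show that, for $\delta<0$,
$$
M=\chi\eta-\chi_2\eta^2+O(\eta^3),\qquad
\chi\sim\frac{c_1c_3}{|\delta|},\qquad \chi_2\sim\frac{c_1^2c_2c_3}{|\delta|^3}.
$$
By (11), $\lim_{\eta\downarrow0}\langle Y_0^2\rangle/\eta\sim c_1c_4/|\delta|$. Substitution in (1) gives the stated asymptotics of $I$.

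For $\delta>0$, $M$ tends to a positive limit and $\eta\,\partial_\eta M\to0$. At $W_c$, $M$ is analytic in $\sqrt\eta$ with a simple zero. In both cases $\chi=\infty$, and the ratio in (1) is $O(\eta)$.

Along the path $0,x_1,\dots,x_n=y$ we have $|g_{0y}|=|g_{00}|\prod_k|\Gamma_{x_k}|$. Apply the first identity of Lemma 1 at each vertex, starting from $y$. The endpoints have $K$ side branches each and the interior vertices have $K-1$, so
$$
\langle|g_{0y}|^2\rangle=\int\phi_\eta F^K\;T_\eta^{\,n-1}\mathcal J_1[\phi_\eta F^K]\;t\,dt,\qquad
T_\eta f=\mathcal J_1[\phi_\eta F^{K-1}f].
$$
When the physical solution tends to an insulating one, Lemma 3(i) and (8) give
$$
C_n\sim\frac{K+1}K\Big(\int\phi A^Ke\,t\,dt\Big)^2(K\lambda)^n\qquad(n\to\infty). \tag{13}
$$
This proves (b). The localization length is $\xi=-1/\ln(1+\delta)\sim1/|\delta|$.

### Dependence on the disorder strength

It remains to prove (c). Put
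$$
u=Wt,\qquad \kappa=K/W^2,\qquad \theta=\kappa^2/(3K),\qquad \alpha=3\theta\sqrt{\pi/8}.
$$
The kernel bounds give
$$
|\mathcal J_3f|\le\frac{\theta u^2}{2K}\int|f|\,u'du'. \tag{14}
$$
Every insulating solution therefore satisfies $1-A^{K-1}\le(K-1)(1-A)\le\theta u^2/2$. For $|f|\le1$ the kernel bounds also give
$$
Tf(0)-Tf(t)\le\alpha u/K. \tag{15}
$$

*A criterion for the metal.* Let $f$ be positive definite, with $f(0)=1$ and $1-f\le\alpha u$. The inequality $xy\ge1-(1-x)-(1-y)$ for $x,y\le1$ gives
$$
K\,Tf(0)\ge\kappa\int e^{-u^2/2}\Big(1-\frac{\theta u^2}2-\alpha u\Big)u\,du
=\kappa\Big(1-\theta-\frac{3\pi}4\theta\Big)\ge G(\kappa),
$$
where $G(\kappa)=\kappa(1-1.12\,\kappa^2/K)$.

If $G(\kappa)>1$, then by (15) the function $Tf/Tf(0)$ satisfies the same hypotheses as $f$. Iterating from $f=1$ gives $K\lambda\ge G(\kappa)>1$ for every insulating solution. By Lemma 3(iii), $\liminf_{\eta\downarrow0}M>0$.

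For $K\ge8$ we have $G(3/2)>1$, so $\kappa_c=K/W_c^2\le3/2$. Since $K\lambda=1$ at $W_c$, we also have $G(\kappa_c)\le1$. Hence
$$
W_c^2\ge K-1.12\,\kappa_c^2\ge K-2.52 .
$$

*Transversality.* Let $K\ge8$ and $\kappa\le3/2$, so that $\theta\le3/32$. By (7), the map $A\mapsto1-\mathcal J_3[\phi A^K]$ preserves isotropic characteristic functions. By (14), it contracts the distance $\sup|A-\tilde A|/u^2$ by the factor $\theta$.

The insulating solution thus exists and is unique, and it is continuous in $W$ by compactness. The same contraction bound makes $1-L$ invertible, so the solution is analytic in $W$. Let a dot denote $W\partial_W$ at fixed $t$. Differentiating the equation and using (14) gives
$$
|\dot A|\le\frac{\theta u^2}{K(1-\theta)} .
$$

Consider a point where $K\lambda=1$, and now normalize $e(0)=1$. Then (15) gives $1-e^2\le2(1-e)\le2\alpha u$. By (8), $\dot\lambda$ has the sign of $\int\dot m\,e^2u\,du$, where
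$$
\dot m=e^{-u^2/2}\big(-u^2A^{K-1}+(K-1)A^{K-2}\dot A\big).
$$
Therefore
$$
\begin{aligned}
-\int\dot m\,e^2u\,du&\ge\int u^3e^{-u^2/2}\Big(1-\frac{\theta u^2}2-2\alpha u-\frac\theta{1-\theta}\Big)du\\
&=2\Big[1-\Big(2+\frac{9\pi}4\Big)\theta-\frac\theta{1-\theta}\Big].
\end{aligned}
$$
For $\theta\le3/32$ the bracket exceeds $1-0.851-0.104>0$.

Every zero of $K\lambda-1$ in the range $\kappa\le3/2$ thus has a negative derivative in $W$, so $W_c$ is the only one. This proves $\delta'(W_c)<0$. For $W>W_c$, the physical solution tends to the insulating one by Lemma 3(iii), and (13) gives exponential decay. For $\kappa_c<\kappa\le3/2$ we have $K\lambda>1$, and hence $\liminf_{\eta\downarrow0}M>0$.

Finally, let $K\ge18$. Then $G(13/4)>1$, and concavity of $G$ covers the range $3/2\le\kappa\le13/4$. For $\kappa>13/4$ we have $3W^2<12K/13<K-K^{1/K}$, so Lemma 2 applies. This completes the proof of the theorem. ∎

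## 4 Discussion

The critical behavior on a random graph does depend on the symmetry class. In class C the transition is visible in the averaged DOS, which obeys the scaling law (2) at every degree. For $K\ge8$,
$$
\rho(0)\propto W_c-W,\qquad \xi\propto\chi\propto(W-W_c)^{-1},\qquad I\propto(W-W_c)^2,
$$
on the respective sides of $W_c$. This agrees with the percolation-type behavior of the solvable network [6] and establishes it for a tight-binding Hamiltonian. The orthogonal class, by comparison, is predicted to have an essential singularity and a discontinuous IPR.

A heuristic explanation is that a zero-energy resonance in class C requires all three components of $X$ to be small. The mean of $|g|^2$ therefore stays finite and controls the transition, whereas a fractional moment is needed in the orthogonal class. This is consistent with the class-dependent symmetry of multifractal exponents [20].

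Some questions remain open. For $2\le K\le7$, the zero of $\delta$ is shown only to have finite odd order. The laws in terms of $\delta$ hold there, but linearity in $W_c-W$ is not proved. For $K<18$, we have not excluded insulating windows between the weak-disorder metal and the metal adjacent to $W_c$.

Our localization statements concern $E=0$, with $N\to\infty$ taken first. They do not determine the spectral type at $E\neq0$ or the fractal dimensions of individual eigenvectors. Anisotropic disorder and the other BdG classes require a separate analysis.
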